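\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\T}{\theta}
\newcommand{\ok}{\overline{k}}
\newcommand{\td}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
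\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\dig}{\operatorname{dig}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Thakur's $v$-adic Multiple Zeta Values]{On the Non-vanishing and Transcendence of Thakur's $v$-adic Multiple Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Thakur's interpolated $v$-adic multiple zeta values at positive integers are transcendental, apart from the zeros in depth one found by Goss.
This holds for every finite place $v$ of $\Fq(\T)$ and every $q$, and it confirms Shen's conjecture on the zeros of these values at all positive indices.
The proof combines Mahler's method with a local study of the Anderson-Thakur polynomials, whose Taylor coefficients are related to power sums at negative integers.
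\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A standard way to obtain a $p$-adic special function is to delete the terms divisible by $p$ from a classical sum or product and then to interpolate.
The Kubota-Leopoldt zeta function and Morita's gamma function arise in this way, and Furusho-Komori-Matsumoto-Tsumura \cite{FKMT17} carried out a similar construction for multiple zeta functions.
Real multiple zeta values are sums of positive numbers, so they cannot vanish.
No such argument survives the interpolation, and non-vanishing becomes a serious question.

Over the rational function field in positive characteristic, Thakur \cite[Section 5.10]{Tha04} introduced both $\infty$-adic multiple zeta values and their interpolations at a finite place $v$.
He proved that the $\infty$-adic values at positive integers never vanish \cite{Tha09}, and Chang \cite{Cha14} proved that they are transcendental.
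On the $v$-adic side, the case of depth one was settled by Goss \cite{Gos79} and Yu \cite{Yu91}.
In higher depth, Shen \cite{Shen22} obtained non-vanishing when $v$ has degree one and conjectured it for every $v$.

The purpose of this paper is to prove the $v$-adic counterparts of the theorems of Thakur and Chang, in every depth and at every finite place.

\subsection{The main result}

Let $q=p^f$ be a prime power, $A:=\Fq[\T]$ and $k:=\Fq(\T)$.
We fix a monic irreducible $v\in A$ of degree $\delta$.
We write $k_v$ for the completion of $k$ at $v$, $\CC_v$ for the completion of an algebraic closure of $k_v$, and $\ok$ for the algebraic closure of $k$ in $\CC_v$.
\textit{Thakur's $v$-adic multiple zeta values} are
$$
\zeta_v(s_1,\dots,s_r):=\sum_{d_1>\dots>d_r\geq0}\td S_{d_1}(s_1)\cdots\td S_{d_r}(s_r)\in k_v,
\qquad
\td S_d(s):=\sum_{\substack{a\in A\text{ monic}\\ \deg a=d,\ v\nmid a}}\frac1{a^s}.
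$$
The integer $r$ is the \textit{depth} and $s_1+\dots+s_r$ is the \textit{weight}.

\begin{thm}[see Theorem \ref{thm-main}] \label{thm-intro}
Let $s_1,\dots,s_r$ be positive integers.
Then $\zeta_v(s_1,\dots,s_r)$ is transcendental over $k$, unless $r=1$ and $q-1$ divides $s_1$, in which case it is zero.
\end{thm}

In particular, Shen's conjecture holds at all positive indices.
We also show that the algebra generated by these values is graded by the weight, and that the values with no entry divisible by $q-1$ are linearly independent over $\ok$.

\begin{rem}
Shen's conjecture was formulated for negative and $p$-adic indices as well.
Some restriction on the indices is necessary: in \S\ref{subsubsec-comparison}, we give a counterexample at negative integers whenever $q>2$ and $\delta\geq2$.
\end{rem}

\begin{rem}
Chang-Mishiba \cite{CM21} defined another family of $v$-adic multiple zeta values, by continuation of Carlitz multiple polylogarithms.
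In depth one, the two families agree up to an Euler factor.
This paper concerns Thakur's family only.
\end{rem}

\subsection{Outline of the paper}

We review power sums and earlier results in \S\ref{subsec-mzv}, place Thakur's values among more general iterated sums in \S\ref{subsec-iterated}, and give the full statement in \S\ref{subsec-main}.

The proof occupies \S\ref{sec-proof}.
After the preliminaries of \S\ref{subsec-prelim}, we show in \S\ref{subsec-relations} that all linear relations among the iterated sums come from summation by parts.
This reduces the theorem to showing that certain sums, attached to indices of depth two and three, do not telescope.
An obstruction to telescoping is found in the Taylor expansions computed in \S\ref{subsec-local}.
We prove that the obstruction is non-zero in \S\ref{subsec-telescoping}, and finish in \S\ref{subsec-conclusion}.

\section{Interpolated multiple zeta values}

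\subsection{Power sums and multiple zeta values} \label{subsec-mzv}

\subsubsection{Power sums}

We call an integer \textit{even} if it is divisible by $q-1$, and \textit{odd} otherwise.
The sum of the base $q$ digits of $n\geq0$ is denoted by $\dig(n)$.
Let $A_{+,d}$ be the set of monic polynomials of degree $d$, which is empty for $d<0$, and put $S_d(s):=\sum_{a\in A_{+,d}}a^{-s}$.
Removing the multiples of $v$ gives
\begin{equation} \label{eq-remove}
\td S_d(s)=S_d(s)-v^{-s}S_{d-\delta}(s).
\end{equation}
Put $\T_j:=\T^{q^j}$ for $j\in\ZZ$.
For $i\geq0$, put $D_i:=\prod_{j=0}^{i-1}(\T_i-\T_j)$ and $\ell_i:=\prod_{j=1}^{i}(\T-\T_j)$.
By Carlitz (see \cite[Chapter 3]{Gos96}),
\begin{equation} \label{eq-carlitz}
E_d(z):=\sum_{i=0}^d\frac{z^{q^i}}{D_i\ell_{d-i}^{q^i}}
\quad\text{satisfies}\quad
1-E_d(z)=\prod_{a\in A_{+,d}}\Bigl(1-\frac za\Bigr).
\end{equation}

\subsubsection{Earlier results on non-vanishing}

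Goss \cite{Gos79} showed that $\zeta_v(s)=0$ for even $s$.
Using the work of Anderson-Thakur \cite{AT90}, Yu \cite{Yu91} showed that $\zeta_v(s)$ is transcendental for odd $s>0$.

The non-vanishing theorems in higher depth of Thakur \cite{Tha09}, Shi \cite{Shi22} and Shen \cite{Shen22} all exhibit a single dominant term of the series, by means of Sheats' combinatorics \cite{She98}.
For $\zeta_v$ with $\delta\geq2$, many terms can be $v$-adic units at once, so there is no dominant term in general.

\subsubsection{Earlier results on transcendence} \label{subsubsec-earlier}

Chen \cite{Che23} proved for $\delta=1$ that the $v$-adic Carlitz multiple polylogarithms at algebraic points generate an algebra graded by the weight, whose linear relations are defined over $k$.
Tsui \cite{Tsu26} extended this to every $v$.
Matsuzuki \cite{Mat26} obtained algebraic independence results for such values when $\delta=1$.
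A grading theorem shows that a value of positive weight is zero or transcendental, but it does not decide which.
Part (2) of Theorem \ref{thm-main} is close to the theorems of Chen and Tsui, and our main contribution is the non-vanishing in part (1).

\subsection{Iterated sums} \label{subsec-iterated}

\subsubsection{The shift operators}

Let $x,u$ be variables, and let $\cP:=\bigcup_n\ok[x^{1/p^n}]$.
For $j\in\ZZ$, put $x_j:=x^{q^j}$ and define $u_j$ by
$$
u_0:=u,\qquad u_{j-1}=(\T-x_j)u_j.
$$
Let $\tau$ be the $\ok$-automorphism of the fraction field of $\cP[u]$ with $\tau x_j=x_{j+1}$ and $\tau u_j=u_{j+1}$, and let $\sigma:=\tau^{-1}$.
For $w\geq1$, the elements of $\cP u^w$ are said to have \textit{weight} $w$.
The \textit{values} of $F=g(x)u^w$ are
$$
F(d):=g(\T_d)/\ell_d^w\quad(d\geq0),
\qquad
F(d):=0\quad(d<0).
$$
They determine $F$.
Since $\sigma F=g(x_{-1})(\T-x)^wu^w$, we have $(\sigma F)(d)=F(d-1)$.

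\subsubsection{The Anderson-Thakur polynomials}

Put
$$
\cE(z):=\sum_{i\geq0}\frac{(u_{-i}z)^{q^i}}{D_i}
\qquad\text{and}\qquad
Z:=\cE-\cE^q,
$$
and define $H_s,W_s\in\cP u^s$ by
$$
\sum_{s\geq1}H_sz^s=\frac{uz}{1-\cE},
\qquad
\sum_{s\geq0}W_sz^s=\frac{uz}{Z}.
$$
Up to normalization, the $H_s$ are the polynomials of \cite{AT90}.
The logarithmic derivative of \eqref{eq-carlitz} gives $H_s(d)=S_d(s)$.
We use $W_s$ only for even $s>0$.
In that case $H_s=W_s-\sigma W_s$ by Lemma \ref{lem-E} below, so $W_s(d)=\sum_{i\leq d}S_i(s)$.
In view of \eqref{eq-remove}, we set
$$
\td H_s:=H_s-v^{-s}\sigma^\delta H_s,
\qquad
\td W_s:=W_s-v^{-s}\sigma^\delta W_s.
$$

\begin{defn}
For $w\geq1$, let $\cJ_w$ be the space of all $g(x)u^w\in\cP u^w$ such that $g$ vanishes at every root of $v$.
Let $\cT$ be the tensor algebra of $\cJ:=\bigoplus_w\cJ_w$ over $\ok$, graded by the total weight.
A \textit{word} is a pure tensor $\bP=(P_1,\dots,P_r)$ of homogeneous elements, called its \textit{letters}.
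We define a linear map $I:\cT\to\CC_v$ by $I(\emptyset):=1$ and
$$
I(P_1,\dots,P_r):=\sum_{d_1>\dots>d_r\geq0}P_1(d_1)\cdots P_r(d_r).
$$
\end{defn}

As $d$ grows in a class modulo $\delta$, the point $\T_d$ tends to a root of $v$, and every root occurs.
For $g(x)u^w\in\cJ_w$, the valuation of $g(\T_d)$ grows exponentially, while that of $\ell_d$ is $\lfloor d/\delta\rfloor$.
So the series converges.
The same remark shows that an element of $\cP u^w$ with $v$-integral values lies in $\cJ_w$.
Thus $\td H_s,\td W_s\in\cJ_s$, and
$$
\zeta_v(s_1,\dots,s_r)=I(\td H_{s_1},\dots,\td H_{s_r}).
$$

\subsubsection{Summation by parts}

For words $\bP,\bQ$ and a homogeneous $R\in\cJ$, put
\begin{equation} \label{eq-rel}
\rel(\bP,R,\bQ):=(\bP,R-\sigma R,\bQ)-(\bP\cdot\sigma R,\bQ)+(\bP,R\cdot\bQ).
\end{equation}
Here $\sigma R$ multiplies the last letter of $\bP$, and $R$ multiplies the first letter of $\bQ$.
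A term is omitted if the letter in question does not exist.
Let $\cR\subseteq\cT$ be the span of these elements.
We have $I(\cR)=0$, because
$$
\sum_{d''<d<d'}(R-\sigma R)(d)=(\sigma R)(d')-R(d''),
\qquad R(-1)=0,
\qquad \lim_{d\to\infty}R(d)=0.
$$

\subsection{The main result} \label{subsec-main}

\subsubsection{The statement}

For $w\geq0$, let $\mathcal Z_w$ be the $k$-span of the monomials of total weight $w$ in the values of $\zeta_v$ at positive indices.

\begin{thm} \label{thm-main}
The following hold for every $q$ and every $v$.
\begin{enumerate}
\item For positive integers $s_1,\dots,s_r$, the value $\zeta_v(s_1,\dots,s_r)$ is zero if $r=1$ and $s_1$ is even, and is transcendental over $k$ otherwise.
\item The natural map $\ok\otimes_k\bigoplus_{w\geq0}\mathcal Z_w\to\CC_v$ is injective.
\item The number $1$ and the values $\zeta_v(s_1,\dots,s_r)$ with all $s_i$ positive and odd are linearly independent over $\ok$.
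\end{enumerate}
\end{thm}

\subsubsection{A comparison with Shen's conjecture} \label{subsubsec-comparison}

Shen \cite[Section 2]{Shen22} lists certain \textit{trivial zeros} of $\zeta_v$ of depth $r>1$.
Each of them has a negative entry and depth at least three.
The conjecture states that these, together with the even points in depth one, are the only zeros.
At positive indices, this is the non-vanishing in Theorem \ref{thm-main}(1).

At negative indices the conjecture fails.
Let $q>2$ and $\delta\geq2$.
Then $S_d(-1)=0$ for $d\geq1$, so $\td S_d(-1)=0$ unless $d\in\{0,\delta\}$.
Also, $S_d(1-q)$ equals $1$ for $d=0$, equals $-1$ for $d=1$, and vanishes for $d\geq2$.
Hence
$$
\zeta_v(-1,1-q)=\td S_\delta(-1)\sum_{d<\delta}S_d(1-q)=0.
$$

\section{Proof of the main result} \label{sec-proof}

\subsection{Preliminary lemmas} \label{subsec-prelim}

Besides Yu's theorem, we use two results from the literature.
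The first belongs to Mahler's method.

\begin{thm}[Fernandes {\cite[Corollary 1.1]{Fer19}}] \label{thm-fernandes}
Let $K$ be a finite extension of $\FF(T)$, where $\FF$ is a finite field.
Embed $\overline K$ in the completed algebraic closure of $\FF(\!(1/T)\!)$.
Let $\varphi=(\varphi_1,\dots,\varphi_n)^{\mathrm{tr}}$ be a vector of convergent series in $K[[X]]$ with $\varphi(X^m)=M(X)\varphi(X)$, where $m\geq2$ and $M\in\mathrm{GL}_n(K(X))$.
Let $X_0\in\overline K$ lie in their disc of convergence, with $0<|X_0|<1$, and suppose that no $X_0^{m^i}$ with $i\geq0$ is a pole of $M$ or $M^{-1}$.

If the $\varphi_i$ are linearly independent over $\overline K(X)$ and generate a regular extension of $\overline K(X)$, then the $\varphi_i(X_0)$ are linearly independent over $\overline K$.
\end{thm}

The second follows from Sheats' work \cite{She98}; see B\"ockle \cite{Boc13} or Shi \cite{Shi22} for this formulation.

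\begin{thm} \label{thm-sheats}
For $e\geq1$ and $n\geq0$, we have $S_n(-e)\neq0$ if and only if $\dig(p^re)\geq n(q-1)$ for all $0\leq r<f$.
\end{thm}

We write $[Z^n]$ for the coefficient of $Z^n$, and similarly for other monomials.
The operator $\tau$ acts on series in $z$ through their coefficients.

\begin{lem} \label{lem-E}
(1) We have $\cE(z)=\tau\cE(\T z)-x_1\tau\cE(z)$ and $Z=(\T-x_1)\tau\cE(z)$.

(2) As series in $Z$,
$$
\cE=\sum_{i\geq0}Z^{q^i}
\qquad\text{and}\qquad
z=\sum_{i\geq0}\frac{Z^{q^i}}{\ell_iu_i}.
$$

(3) Let $1\leq\rho\leq q-1$ with $\rho\equiv s\pmod{q-1}$.
Then $H_s=[Z^0]\,z^{-s}\cE^\rho$.
If $s$ is even, then $W_s=[Z^0]\,z^{-s}$, $H_s=W_s-\sigma W_s$, and $\deg_x(W_s/u^s)\leq sq/(q-1)$.
\end{lem}

\begin{proof}
(1) Compare coefficients, using $u_{-i}^{q^i}=(\T_i-x_1)u_{1-i}^{q^i}$ and $D_i=(\T_i-\T)D_{i-1}^q$.

(2) The first formula is clear.
By (1), the coefficient of $z^{q^h}$ in the second sum is
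$$
\sum_{i=0}^h(\T_i-x_{i+1})c_i,
\qquad
c_i:=\frac{u_{i+1-h}^{q^h}}{D_{h-i}^{q^i}\ell_iu_i}.
$$
It equals $1$ for $h=0$.
For $h>0$, multiply by $\T_h-\T$ and use
\begin{align*}
(\T_h-\T)(\T_i-x_{i+1})&=(\T_h-\T_i)(\T-x_{i+1})-(\T_h-x_{i+1})(\T-\T_i),\\
c_i(\T_h-\T_i)(\T-x_{i+1})&=c_{i+1}(\T_h-x_{i+2})(\T-\T_{i+1})\qquad(i<h).
\end{align*}
The sum telescopes to zero.

(3) We have $dZ=u\,dz$ and $1/(1-\cE)=(\cE+\dots+\cE^{q-1})/Z$.
Changing variables in the residues of $z^{-s}u\,dz/(1-\cE)$ and $z^{-s}u\,dz/Z$ gives the formulas for $H_s$ and $W_s$.
Only $\cE^\rho$ contributes to $H_s$, since all exponents of $Z$ in $z^{-s}\cE^i$ are congruent to $i-s$ modulo $q-1$.
By (1), $\sigma(u/Z)=u/\cE$, and $u/Z-u/\cE=u\cE^{q-1}/Z$.
This gives $W_s-\sigma W_s=H_s$.
The degree bound follows from (2), as $\deg_x(u/u_i)=(q^i-1)q/(q-1)$.
\end{proof}

The next lemma produces power sums at negative integers.
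It rests on the well-known invariance of the coefficient of $(\xi_0\cdots\xi_n)^{q-1}$ under linear substitutions.

\begin{lem} \label{lem-socle}
Let $n,\rho\geq0$, and let $e=\sum_be_bq^b\geq1$ be written in base $q$.
Suppose that $\dig(e)+\rho=(n+1)(q-1)$.
For $Q\in\ok[T]$ of degree at most $n$, put
$$
\Pi_e(Q):=([T^n]Q)^\rho\prod_bQ(\T_b)^{e_b}.
$$
Then for any basis $Q_0,\dots,Q_n$ of this space of polynomials, the coefficient of $(\xi_0\cdots\xi_n)^{q-1}$ in $\Pi_e(\sum\xi_hQ_h)$ lies in $\ok^\times S_n(-e)$ if $\rho>0$, and in $\ok^\times S_{n+1}(-e)$ if $\rho=0$.
\end{lem}

\begin{proof}
The ideal $(\xi_0^q,\dots,\xi_n^q)$ is stable under $\mathrm{GL}_{n+1}(\ok)$.
In degree $(n+1)(q-1)$, the quotient by it is the line spanned by $(\xi_0\cdots\xi_n)^{q-1}$.
So we may take $Q_h=T^h$.
Up to sign, the coefficient is then the sum of $\Pi_e(Q)$ over all $Q\in\Fq[T]$ of degree at most $n$.
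For $\rho>0$, this sum is $-S_n(-e)$.
For $\rho=0$, it equals $\sum_Q\prod_b(\T_b^{n+1}+Q(\T_b))^{e_b}=S_{n+1}(-e)$, because a polynomial of degree less than $(n+1)(q-1)$ sums to zero over $\Fq^{n+1}$.
\end{proof}

\subsection{Linear relations among iterated sums} \label{subsec-relations}

The space $\cJ$ and the map $\sigma$ are defined over $k$.
Choose a set $V$ of homogeneous elements of $\cJ$, with coefficients in $k$, that gives a basis of $\cJ/(1-\sigma)\cJ$.

We regard $\T$ as a constant and $x$ as a Mahler variable, an idea of Denis \cite{Den06}.
We also treat $v$ as an infinite place, as Adam and Chang-Wei-Yu did for gamma values (see \cite{CWY24}).
The argument with a minimal relation is standard in the theory of nested sums, which goes back to Karr \cite{Kar81}.

\begin{prop} \label{prop-independent}
The numbers $I(\bP)$, for $\bP$ a word with letters in $V$, are linearly independent over $\ok$.
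\end{prop}

\begin{proof}
Fix a finite set of such words, closed under taking initial segments.
Let $\varepsilon\in k_v$ be the root of $v$ with $|\T-\varepsilon|<1$.
Choose a multiple $n\geq0$ of $\delta$ such that all the letters lie in $k[x_{-n},u]$, and put $X:=x_{-n}-\varepsilon$.
Then $\Phi:=\tau^\delta$ sends $X$ to $X^{q^\delta}$, and it extends to $\ok(\!(X)\!)[u^{\pm1}]$.
The polynomial $\lambda:=u/\Phi u=\prod_{j=1}^\delta(\T-x_j)$ takes the value $v$ at $X=0$.
Comparing lowest terms in $X$, we find:
\begin{equation} \label{eq-fixed}
\text{if $0\neq g\in\ok(\!(X)\!)u^w$ and $\Phi g=g$, then $w=0$ and $g\in\ok$.}
\end{equation}

For $\bP=(P_1,\dots,P_r)$ of weight $w$, define
$$
F_\bP=\varphi_\bP(X)u^w:=\sum_{d_1>\dots>d_r\geq0}\tau^{d_1}P_1\cdots\tau^{d_r}P_r.
$$
For a letter $P=g(x)u^s$, we have $\tau^dP=g(x_d)u^s/\prod_{j=1}^d(\T-x_j)^s$.
The numerator $g(x_d)$ is one of finitely many polynomials without constant term, evaluated at $X^{q^d}$.
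Moreover, $|\T-x_j|\geq|\T-\varepsilon|$ for $j\geq1$ when $|X|^{q^{n+1}}<|\T-\varepsilon|$.
So $\varphi_\bP$ lies in $k(\varepsilon)[[X]]$ and converges on this disc.
Its value at $X_0:=(\T-\varepsilon)^{1/q^n}$ is $I(\bP)$.

Separating the indices $d_i\geq\delta$ from the others gives
\begin{equation} \label{eq-mahler}
\Phi F_{(\bQ,P)}=F_{(\bQ,P)}-(P+\tau P+\dots+\tau^{\delta-1}P)F_\bQ+\cdots.
\end{equation}
The remaining terms are combinations of the $F_{\bQ'}$, for proper initial segments $\bQ'$ of $\bQ$, with coefficients in $k(\varepsilon)[X,\lambda^{-1},u]$.
Thus the $\varphi_\bP$ satisfy a triangular Mahler system whose diagonal entries are powers of $\lambda$.
The polynomial $\lambda$ does not vanish at any $X_0^{q^{\delta i}}$.
We apply Theorem \ref{thm-fernandes} with $K=k(\varepsilon)$ and $T=1/(\T-\varepsilon)$.
Two hypotheses remain to be checked.

\textit{Regularity.}
The extension $\ok(\!(X)\!)/\ok(X)$ is separable, as $X$ is a $p$-basis of both fields.
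Adjoin the $\varphi_\bP$ one at a time, in order of length.
It suffices to show that each is transcendental or purely inseparable over the field $L$ generated before it.
If $\varphi_\bP$ is algebraic over $L$, let $\varphi$ be a $p$-power of it that is separable over $L$.
We have $\Phi L\subseteq L$ and $\Phi\varphi\in\lambda^w\varphi+L$ for some $w>0$.
Let $m$ be the degree and $\Delta$ the discriminant of the minimal polynomial of $\varphi$.
Applying $\Phi$ to this polynomial gives the minimal polynomial of $\Phi\varphi$, so $\Phi\Delta=\lambda^{wm(m-1)}\Delta$.
Then $m=1$ by \eqref{eq-fixed}.

\textit{Linear independence over $\ok(X)$.}
Suppose that there is a relation.
Choose one whose maximal word length $r$ is least, and which has the fewest words of length $r$.
Let $(\bQ,P_0)$ be one of those words.
Write the relation as $\sum g_\bP F_\bP=0$, homogeneous in $u$, with $g_{(\bQ,P_0)}=1$.
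Apply $\Phi$, use \eqref{eq-mahler}, and subtract the original relation.
By minimality, all coefficients of the result vanish.

So the $g_\bP$ with $\bP$ of length $r$ are fixed by $\Phi$.
By \eqref{eq-fixed}, they are constants, and they vanish unless $\bP$ has the weight of $(\bQ,P_0)$.
Hence $P:=\sum_{P'\in V}g_{(\bQ,P')}P'$ is a non-zero homogeneous element of the span of $V$, say of weight $w$.
The coefficient of $F_\bQ$ gives
$$
(1+\tau+\dots+\tau^{\delta-1})(\tau g_\bQ-g_\bQ-P)=0.
$$
Thus $\tau g_\bQ-g_\bQ-P$ is fixed by $\Phi$, and it vanishes by \eqref{eq-fixed}.
So $P=R-\sigma R$, where $R:=\tau g_\bQ=g(x)u^w$.

If the largest pole order of $g$ at a point of $\ok$ were $\mu>0$, then that of $g(x_{-1})$ would be $\mu/q$, and $P$ would have a pole.
So $g\in\cP$.
At each root $\varepsilon'$ of $v$ we have $g(\varepsilon')=(\T-\varepsilon')^wg(\varepsilon'^{1/q})$.
Iterating $\delta$ times gives $g(\varepsilon')=v^wg(\varepsilon')$, so $g(\varepsilon')=0$.
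Therefore $R\in\cJ$, which contradicts the choice of $V$.
\end{proof}

\begin{cor} \label{cor-kernel}
The kernel of $I$ is $\cR$.
Moreover, the following hold for every word $\bP=(P_1,\dots,P_r)$ with $r\geq1$.
\begin{enumerate}
\item $I(\bP)$ is zero or transcendental over $k$.
\item If $r=1$ and $I(\bP)=0$, then $P_1\in(1-\sigma)\cJ$.
\item If $I(P_1,\dots,P_j)$ and $I(P_{j+1},\dots,P_r)$ are non-zero for some $j$, then $I(\bP)\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq-rel} and induction on the length, every word is congruent modulo $\cR$ to a combination of words of the same weight with letters in $V$.
With Proposition \ref{prop-independent}, this gives the kernel, (1) and (2).

For (3), consider the deconcatenation map $\bP\mapsto\sum_{\bP=(\bP',\bP'')}\bP'\otimes\bP''$.
It sends $\rel(\bP,R,\bQ)$ to
$$
\sum_{\bP=(\bP',\bP'')}\bP'\otimes\rel(\bP'',R,\bQ)+\sum_{\bQ=(\bQ',\bQ'')}\rel(\bP,R,\bQ')\otimes\bQ''.
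$$
Project the first factor to the weight of $(P_1,\dots,P_j)$, apply $I$ to both factors, and multiply.
The resulting linear map vanishes on $\cR$, and it sends $(P_1,\dots,P_r)$ to $I(P_1,\dots,P_j)I(P_{j+1},\dots,P_r)$.
\end{proof}

\subsection{Taylor expansions of the Anderson-Thakur polynomials} \label{subsec-local}

\subsubsection{Expansions at \texorpdfstring{$x=\T$}{x=theta}}

We expand in the ring $\bigcup_n\ok[[y^{1/p^n}]]$ and its fraction field.
Let $\iota$ be the $\ok$-algebra homomorphism on $\cP[u_j^{\pm1}\mid j\in\ZZ]$ given by
$$
\iota(x):=\T+y,
\qquad
\iota(u_j):=\frac1{\ell_j}\prod_{l>j}\Bigl(1-\frac{y^{q^l}}{\T-\T_l}\Bigr)\quad(j\geq0).
$$
These formulas are compatible with $u_{j-1}=(\T-x_j)u_j$.
For $F\in\cP u^w$ and $d\in\ZZ$, put $F[d]:=\iota(\tau^dF)$.
Its constant term is $F(d)$.

Let $N\in p^{\ZZ}$.
An \textit{exponent} of a series $\cX$ is a number $\kappa$ with $[y^\kappa]\cX\neq0$, and $\ord\cX$ is the least exponent.
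We say that $\cX$ has \textit{step} $N$ if all its exponents lie in $N\ZZ$.
For example, $\iota(u_j)$ has step $q^{j+1}$.
Its order is $1$ for $j<0$ and $0$ for $j\geq0$.
We put
\begin{align*}
\kappa_N(\cX)&:=\text{the least exponent of $\cX$ outside $qN\ZZ$ (or $\infty$ if there is none)},\\
\ang s_N&:=\text{the least element of $N\ZZ\setminus qN\ZZ$ which is at least $s$}.
\end{align*}
Note that $s\leq\ang s_N<s+2N$.

The next proposition is the key to non-vanishing.
Its first part is a form of the known link between Anderson-Thakur polynomials and hyperderivatives of power sums (cf.\ \cite{CGM21}).

\begin{prop} \label{prop-local}
For each $s\geq1$, there is $N_s\in p^\ZZ$ with the following properties.
Let $(F,N)$ be $(H_s,N_s)$ or, for even $s$, $(W_s,qN_s)$.
Then:
\begin{enumerate}
\item $F[d]\equiv F(d)\pmod{y^s}$ for all $d\in\ZZ$.
\item $F[d]$ has step $q^dN$ for all $d\in\ZZ$.
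\item $\kappa_{q^dN}(F[d])=\ang s_{q^dN}$ for all $d<0$.
\item $N_s\leq qs$, and $N_s\leq qs/(q-1)$ for even $s$. If $q=2$, then $N_s=2^{\dig(s-1)+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $d<0$, the element $\tau^dF$ is divisible by $(\T-x)^s$.
As $W_s[d]=W_s[d-1]+H_s[d]$, it remains to treat $H_s[d]$ with $d\geq0$.
Work modulo $y^s$, and put $\cE_d:=\iota(\tau^d\cE)$.
For $i>d$, the coefficient of $z^{q^i}$ in $\cE_d$ is divisible by $y^{q^i}$, so $\cE_d$ is a polynomial in $z$.
Its coefficients have step $q^{d+1}$, so $\cE_d=E_d$ for large $d$.
By Lemma \ref{lem-E}(1) and descending induction on $d$, we get $\cE_d(a)=[\T^d]a$ for all $a\in A$ of degree at most $d$.

By \eqref{eq-carlitz}, it follows that $1-\cE_d=(1-E_d)U$ for a polynomial $U$ with $U(0)=1$.
By Euclidean division, $[z^n]U$ is a $k$-linear combination of the $[z^{n'}]\cE_d$ with $n'\geq n+q^d$.
So it is divisible by $y^n$.
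Now take logarithmic derivatives and compare the coefficients of $z^{s-1}$.
This gives $H_s[d]\equiv S_d(s)$.

\textit{The choice of $N_s$, and} (4).
For $t\geq0$, put $\mu(t):=\lfloor\dig(p^ts-1)/(q-1)\rfloor$.
Then $\mu(t+f)=\mu(t)+1$.
Let $t$ be least with $\mu(t)>\max_{0\leq r<f}\mu(r)$.
Then $t\geq f$, and $\mu(t+r)=\mu(t+r-f)+1\leq\mu(t)$ for $0\leq r<f$.
We define $N_s:=p^{-t}q^{\mu(t)+1}$.
Adding a multiple of $f$ to $t$ affects neither these inequalities nor $N_s$.

Comparing values, we have $H_{ps}=H_s^p$ and $W_{ps}=W_s^p$.
So we may replace $(s,N_s)$ by $(p^ts,p^tN_s)$.
Having fixed $d$, we may thus assume that $\mu:=\lfloor\dig(s-1)/(q-1)\rfloor$ satisfies $\mu\geq|d|$, that $N_s=q^{\mu+1}$, and that
\begin{equation} \label{eq-twist}
\dig(p^rs-1)<(\mu+1)(q-1)\qquad(0\leq r<f).
\end{equation}
With $\rho$ as in Lemma \ref{lem-E}(3), we have $\dig(s-1)=\mu(q-1)+\rho-1$.
This forces $s\geq\rho q^\mu$, and (4) follows.

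(2) For $F=H_s$, keep this $\rho$ and put $m:=\mu$.
For $F=W_s$, put $\rho:=0$ and $m:=\mu+1$.
In both cases, $N=q^{m+1}$ and $F=[Z^0]\,z^{-s}\cE^\rho$.
Take $M$ large, and write $e:=q^M-s=\sum_{b<M}e_bq^b$ in base $q$.
Then
$$
\dig(e)+\rho=(M-m)(q-1)+1.
$$
Since $z^{-q^M}=u^{q^M}Z^{-q^M}(1+O(Z^{(q-1)q^M}))$, Lemma \ref{lem-E}(2) gives
\begin{equation} \label{eq-expand}
F=u^{q^M}\,[Z^{q^M}]\Bigl(\sum_{h\geq0}Z^{q^h}\Bigr)^\rho\prod_b\Bigl(\sum_{h\geq b}\frac{Z^{q^h}}{(\ell_{h-b}u_{h-b})^{q^b}}\Bigr)^{e_b}.
\end{equation}
A term of \eqref{eq-expand} expresses $q^M$ as a sum of $(M-m)(q-1)+1$ powers of $q$.
If $q^h$ is one of them, the others add up to $q^M-q^h$, whose digit sum is $(M-h)(q-1)$.
Hence $h\geq m$.
As $\iota(u_{h-b+d})^{q^b}$ has step $q^{h+1+d}$, this proves (2).

(3) By (1) and (2), we must show that $\ang s_{q^i}$ is an exponent of $F[d]$, where $i:=m+1+d$.
Note that $0\leq i\leq m$.
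The terms of \eqref{eq-expand} in which every $h$ exceeds $m$ contribute series of step $q^{i+1}$.
In any other term, the count above shows that $q^m$ occurs exactly $q$ times, and each $q^h$ with $m<h<M$ occurs $q-1$ times.

For $m\leq h<M$, introduce a variable $\xi_h$ and the monic polynomial
$$
Q_h(T):=\prod_{m<l\leq h}(T-x_l)\prod_{h<l<M}(T-\T_l)
$$
of degree $M-m-1$.
Put $Q:=\sum\xi_hQ_h$ and $\xi:=\prod\xi_h$.
The quotient $Q_h(\T_b)/(\ell_{M-1-b}u_{m-b})^{q^b}$ equals $(\ell_{h-b}u_{h-b})^{-q^b}$ if $h\geq b$, and it vanishes if $h<b$.
So the relevant terms add up to
$$
G:=U\cdot[\xi_m\xi^{q-1}]\,\Pi_e(Q),
\qquad
U:=u^{q^M}\prod_b(\ell_{M-1-b}u_{m-b})^{-e_bq^b},
$$
where $\Pi_e$ is given by the formula of Lemma \ref{lem-socle}.
The order of $\iota(\tau^dU)$ is
$$
s^+:=q^M-\sum_{b\geq i}e_bq^b.
$$
This is the least multiple of $q^i$ which is at least $s$.
It is divisible by $q^{i+1}$ exactly when $e_i=0$.

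Let $\overline Q_h$ be obtained from $Q_h$ by substituting $\T_{l+d}$ for $x_l$, and put $\overline Q:=\sum\xi_h\overline Q_h$.
We have $\overline Q_h(\T_{h'})=0$ for $h<h'<M$.
Also $\overline Q_h(\T_h)\neq0$, because $d<0$.
So the $\overline Q_h$ form a basis of the polynomials of degree less than $M-m$.
Furthermore, $\overline Q(\T_i)=\xi_m\overline Q_m(\T_i)$ and $\overline Q_m(\T_i)\neq0$.

Suppose first that $e_i>0$, so that $\ang s_{q^i}=s^+$.
Up to non-zero factors, the coefficient of $y^{s^+}$ in $\iota(\tau^dG)$ is $[\xi_m\xi^{q-1}]\Pi_e(\overline Q)$, and hence $[\xi^{q-1}]\Pi_{e-q^i}(\overline Q)$.
By Lemma \ref{lem-socle}, it is a non-zero multiple of
\begin{equation} \label{eq-sum1}
S_{M-\mu-1}\bigl(-(e-q^i)\bigr).
\end{equation}

Suppose next that $e_i=0$, so that $\ang s_{q^i}=s^++q^i$.
Write
$$
G=U'\cdot[\xi_m\xi^{q-1}]\Bigl(\sum\xi_h\Bigr)^\rho\prod_{b\neq i}\Bigl(\frac{Q(\T_b)}{\T_b-x_{m+1}}\Bigr)^{e_b},
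$$
where $U'$ is $U$ with $u_{m+1-b}$ in place of $u_{m-b}$.
Then $\iota(\tau^dU')$ has order $s^+$ and step $q^{i+1}$.
So we need the coefficient of $Y:=y^{q^i}$ in the expansion of the second factor.
Modulo $Y^2$, the map $\iota\tau^d$ sends $x_{m+1}$ to $\T_i+Y$, and $x_l$ to $\T_{l+d}$ for $l>m+1$.
It therefore sends $Q/(T-x_{m+1})$ to $Q'/(T-\T_i)^2$, where
$$
Q':=\eta\overline Q_m+(T-\T_i)\overline Q,\qquad\eta=Y\xi_m.
$$
Now regard $\eta$ as a new variable.
The polynomials $\overline Q_m$ and $(T-\T_i)\overline Q_h$ form a basis in degree at most $M-m$.
We have $[T^{M-m}]Q'=\sum\xi_h$ and $Q'(\T_i)=\eta\overline Q_m(\T_i)$.
Up to non-zero factors, the required coefficient is $[\eta\xi^{q-1}]\Pi_e(Q')$, and hence $[(\eta\xi)^{q-1}]\Pi_{e+(q-2)q^i}(Q')$.
By Lemma \ref{lem-socle}, it is a non-zero multiple of
\begin{equation} \label{eq-sum2}
S_{M-\mu}\bigl(-(e+(q-2)q^i)\bigr).
\end{equation}

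Finally, \eqref{eq-twist} shows that for $0\leq r<f$,
$$
\dig(p^re)=p^r-1+M(q-1)-\dig(p^rs-1)\geq p^r+(M-\mu-1)(q-1).
$$
Subtracting $q^i$ from $e$ lowers $\dig(p^re)$ by at most $p^r$, since $\dig$ is subadditive.
If $e_i=0$, adding $(q-2)q^i$ to $e$ involves no carry in base $p$.
It therefore raises $\dig(p^re)$ by $\dig(p^r(q-2))\geq q-1-p^r$.
By Theorem \ref{thm-sheats}, both \eqref{eq-sum1} and \eqref{eq-sum2} are non-zero.
\end{proof}

We also need a cruder bound that holds for every $N$.

\begin{lem} \label{lem-crude}
Let $s$ be even, let $j\geq1$, and put $\Delta:=sq^{1-j}/(q-1)$.
Then $\ord W_s[-j]\leq s+\Delta$.
If $\kappa_N(W_s[-j])$ is finite, it is at most $s+(2q+2)\Delta$.
\end{lem}

\begin{proof}
Let $N_0$ be the largest step of $W_s[-j]$, and choose $J\geq0$ with $q^{J}\geq N_0$.
By Lemma \ref{lem-E}(3),
$$
\sigma^jW_s=g(x)u_J^s,\qquad g=g_0\prod_{l=1-j}^J(\T-x_l)^s,\qquad g_0\in\cP,\quad\deg_xg_0\leq\Delta.
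$$
Measure multiplicities in terms of $x$, and let $\nu_l$ be that of $g_0$ at $\T_{-l}$.
The multiplicity of $g$ there is $\mu_l=sq^l+\nu_l$.
In particular, $\ord W_s[-j]=\mu_0\leq s+\Delta$.

As $\iota(u_J)$ is a unit of step $pN_0$, the function $g$ is a polynomial in $x^{N_0}$, with non-zero derivative $g'$ in that variable.
Let $n$ be the number of roots of $g$ with multiplicity outside $pN_0\ZZ$.
Then $g'/g$ has $n$ simple poles and vanishes at infinity, so its other zeros have order less than $n$.
Hence $W_s[-j]$ has an exponent outside $pN_0\ZZ$ which is at most $\mu_0+nN_0$.
If $\kappa_N$ is finite, then $pN_0\leq qN$, so this exponent bounds $\kappa_N$.

If $\T_{-l}$ is one of these $n$ roots and $1-j<l\leq J$, then $\nu_l-q\nu_{l-1}=\mu_l-q\mu_{l-1}$ is a non-zero multiple of $N_0$.
So $\nu_l+q\nu_{l-1}\geq N_0$.
A root that is not among the $\T_{-l}$ with $1-j\leq l\leq J$ has multiplicity at least $N_0$ in $g_0$.
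Summing, we get $(n-1)N_0\leq(q+1)\Delta$.
Since $N_0\leq\mu_{1-j}\leq q\Delta$, the bound follows.
\end{proof}

\subsubsection{Symmetries}

The coefficients of $H_s[d]$ and $W_s[d]$ lie in the perfect closure of $k$.
We use automorphisms of this field to rule out cancellation between them.
Let $\Lambda$ be the group of non-zero elements which every substitution $\T\mapsto\omega\T+\omega'$, with $\omega\in\Fq^\times$ and $\omega'\in\Fq$, multiplies by an element of $\Fq^\times$.
For non-zero $\lambda$, put $\chi(\lambda):=\ord_\infty(\lambda)-\ord_\T(\lambda)$.

\begin{lem} \label{lem-symmetry}
(1) The non-zero coefficients of $H_s[d]$ and $W_s[d]$ lie in $\Lambda$.
If $q>2$ and $\delta\geq2$, then $v^n\notin\Lambda$ for all $n\neq0$.

(2) Let $q=2$, and let $*$ be the continuous automorphism of series given by $\T\mapsto1/\T$ and $\T+y\mapsto1/(\T+y)$.
Then $W_s[d]^*=\T^{ds}W_s[d]$.
If $\kappa:=\kappa_N(W_s[d])$ is finite, then $\chi([y^\kappa]W_s[d])=ds+2\kappa$.
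\end{lem}

\begin{proof}
(1) Extend the substitution to series by $y\mapsto\omega y$.
It multiplies $\ell_i\iota(u_{i+d})$ by $\omega^{-d}$.
By Lemma \ref{lem-E}, it multiplies $H_s[d]$ and $W_s[d]$ by $\omega^{-ds}$, which proves the first claim.
For $\delta\geq2$, the substitutions that fix the place $v$ act faithfully on $A/v$, so they form a cyclic group.
For $q>2$, the group of all substitutions is not abelian, so one of them moves $v$.

(2) We have $\ell_i^*=\T^{2-i-2^{i+1}}\ell_i$.
The identity $\prod_{l\geq0}(1+Y^{2^l})=1/(1+Y)$ gives $\iota(u_j)^*=\T^{j-2}\iota(x_{j+1}u_j)$ for $j\geq0$, and the recursion for $u_j$ extends this to all $j$.
So $*$ multiplies $\ell_i\iota(u_{i+d})$ by $\T^d\iota(x_{d+1}/\T^2)^{2^i}$.
In the formula $W_s=[Z^0]z^{-s}$, the second factor only rescales $Z$.
Hence $W_s[d]^*=\T^{ds}W_s[d]$.

The map $*$ preserves the series of step $2N$, and $y^*=\T^{-2}y+O(y^2)$.
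So $\lambda:=[y^\kappa]W_s[d]$ satisfies $\lambda(1/\T)=\T^{ds+2\kappa}\lambda(\T)$, which gives the value of $\chi(\lambda)$.
\end{proof}

\subsection{Three sums that do not telescope} \label{subsec-telescoping}

This subsection is devoted to the following statement.

\begin{prop} \label{prop-telescope}
Suppose that $\delta\geq2$.
Let $a,b,c$ be positive integers with $a,c$ even.
Then none of
$$
\td W_a\td H_b,\qquad
\td H_b\,\sigma\td W_c\ \ (b\text{ odd}),\qquad
\td W_a\td H_b\,\sigma\td W_c
$$
lies in $(1-\sigma)\cJ$.
\end{prop}

\subsubsection{The obstruction}

Let $P$ be one of these elements, of weight $w$, and suppose that $P=R-\sigma R$ with $R\in\cJ_w$.
Put
$$
\Sigma:=\sum_{d=0}^nP[d]=R[n]-R[-1],
$$
with $n$ so large that $R[n]$ is constant modulo $y^w$.
Since $y^w$ divides $R[-1]$, we obtain:
\begin{equation} \label{eq-obstruction}
\text{$\Sigma$ has no exponent $\kappa$ with $0<\kappa<w$.}
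\end{equation}
We will contradict this.
Put
$$
\cA_d:=\td W_a[d],\qquad\cB_d:=\td H_b[d],\qquad\cC_d:=\td W_c[d-1],
$$
and $\alpha:=q^{1-\delta}N_a$, $\beta:=q^{-\delta}N_b$, $\gamma:=q^{-\delta}N_c$.
By Proposition \ref{prop-local}, the series $\cA_d,\cB_d,\cC_d$ are constant modulo $y^a,y^b,y^c$, and they have steps $q^d\alpha,q^d\beta,q^d\gamma$, respectively.
Moreover,
$$
a\geq(q-1)\alpha,\qquad b\geq q\beta,\qquad c\geq q(q-1)\gamma,
$$
and for $d=0,1$,
$$
\kappa_{q^d\alpha}(\cA_d)=\ang a_{q^d\alpha},\qquad
\kappa_{q^d\beta}(\cB_d)=\ang b_{q^d\beta},\qquad
\kappa_\gamma(\cC_0)=\ang c_\gamma.
$$
The constant terms of $\cA_0,\cB_0,\cC_0$ are $1,1,0$.
Those of $\cA_1,\cB_1,\cC_1$ are $1+S_1(a)$, $S_1(b)$ and $1$.
The latter three are non-zero, since $S_1(a)$ and $S_1(b)$ have a pole at $\T=0$.
We use these facts freely, and we put $\cA':=S_1(b)\cA_1$ and $\cB':=(1+S_1(a))\cB_1$.

\begin{lem} \label{lem-cancel}
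We have $\kappa_N(\cX+\cY)=\min(\kappa_N(\cX),\kappa_N(\cY))$ for the following pairs $(\cX,\cY)$:
\begin{enumerate}
\item $(\cA_0,\cB_0)$, if $N\leq\min(\alpha,\beta)$;
\item $(\cA',\cB')$, if $N\leq q\min(\alpha,\beta)$;
\item $(\cB_1,\cC_0)$, if $b$ is odd and $N\leq q\min(\beta,\gamma)$;
\item $(\cA',\cC_0)$ and $(\cB',\cC_0)$, if $q=2$ and $N\leq2\min(\alpha,\beta,\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\kappa:=\kappa_N(\cX)=\kappa_N(\cY)$ is finite.
By the bounds on $N$, the coefficients of $y^\kappa$ in $\cA_d,\cB_d,\cC_0$ come only from the summands
$$
-v^{-a}W_a[d-\delta],\qquad-v^{-b}H_b[d-\delta],\qquad-v^{-c}W_c[-1-\delta].
$$

Let $q>2$.
In (1) and (2) we have $a\neq b$, for otherwise $\alpha=q\beta$ and $\kappa_N(\cX)=\infty$.
In (3) we have $b\neq c$.
So the two coefficients lie in different cosets of $\Lambda$ by Lemma \ref{lem-symmetry}(1), and they cannot cancel.

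Let $q=2$, so that (3) does not occur.
In $H_b[d-\delta]=W_b[d-\delta]-W_b[d-\delta-1]$, only the last term contributes.
We have $\chi(v)=-\delta$, $\chi(1+S_1(a))=a$ and $\chi(S_1(b))>0$.
By Lemma \ref{lem-symmetry}(2), the value of $\chi$ on the coefficient of $y^\kappa$, minus $2\kappa$, is
$$
0,\quad-b,\quad a+\chi(S_1(b)),\quad a,\quad-c
\qquad\text{for}\qquad
\cA_0,\quad\cB_0,\quad\cA',\quad\cB',\quad\cC_0,
$$
respectively.
These values differ within each pair.
\end{proof}

Let $\cX,\cY$ have constant terms $\lambda,\lambda'$.
Then $\cX\cY$ and $\lambda'\cX+\lambda\cY$ have the same coefficient of $y^\kappa$ whenever $\kappa\notin qN\ZZ$ and $\kappa\leq\min(\kappa_N(\cX),\kappa_N(\cY))$.
So the lemma gives
\begin{equation} \label{eq-product}
\kappa_N(\cA_d\cB_d)=\min(\kappa_N(\cA_d),\kappa_N(\cB_d))
\qquad\text{for }d=0,1\text{ and }N=q^d\min(\alpha,\beta).
\end{equation}

\subsubsection{Depth two}

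Let $P=\td W_a\td H_b$ and $N:=\min(\alpha,\beta)$.
The terms of $\Sigma$ with $d\geq1$ have step $qN$, so $\kappa_N(\Sigma)=\kappa_N(\cA_0\cB_0)$.
If $N=\alpha$, this is less than $a+2N\leq w$ by \eqref{eq-product}.
Otherwise $2N\leq\alpha\leq a$, and it is less than $b+2N\leq w$.
Both contradict \eqref{eq-obstruction}.

Let $P=\td H_b\,\sigma\td W_c$ with $b$ odd, and let $N:=\min(q\beta,\gamma)$.
Modulo $y^w$ and series of step $qN$, we have $\Sigma\equiv\cC_0+\cB_1\cC_1$.
The series $\cC_1$ has step $qN$ and constant term $1$.
By Lemma \ref{lem-cancel}(3),
$$
\kappa_N(\cC_0+\cB_1\cC_1)=\min(\kappa_N(\cB_1),\kappa_N(\cC_0)).
$$
If $N=q\beta$, this is less than $b+2N\leq w$.
Otherwise $2N\leq q\beta\leq b$, and it is less than $c+2N\leq w$.
Again this contradicts \eqref{eq-obstruction}.

\subsubsection{Depth three}

From now on, let $P=\td W_a\td H_b\,\sigma\td W_c$.
Put
$$
N:=\min(\alpha,\beta,\gamma),\qquad s:=\min(a,b),\qquad o:=\ord\cC_0.
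$$
Note that $\cA_0\cB_0\cC_0\equiv\cC_0\pmod{y^{o+s}}$ and $o\geq c$.
We record three consequences of \eqref{eq-obstruction}:
\begin{gather}
\kappa_N(\cA_0\cB_0\cC_0)\geq w,\label{eq-T0}\\
\kappa_{q\min(\alpha,\beta)}(\cA_1\cB_1)\geq c,\label{eq-T1}\\
\ang a_{q\alpha}\geq\min(b,c),\qquad\ang b_{q\beta}\geq\min(a,c).\label{eq-T2}
\end{gather}
The first holds because the terms of $\Sigma$ with $d\geq1$ have step $qN$.
Modulo $y^c$, the series $\Sigma$ is $\cA_1\cB_1$ plus a series of step $q^2\min(\alpha,\beta)$, which gives the second.
Modulo $y^{\min(b,c)}$, it is $\cA'$ plus a series of step $q^2\alpha$.
This and the symmetric statement give the third.

\subsubsection{Depth three for \texorpdfstring{$q>2$}{q>2}}

For $q>2$, we have $\ang t_{N'}\leq2t$ whenever $t\geq N'/2$.
Hence $\ang a_{q\alpha}\leq2a$ and $\ang b_{q\beta}\leq2b$.
By \eqref{eq-product} and \eqref{eq-T1}, we get $c\leq2\max(a,b)$.
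By \eqref{eq-T2}, either $c\leq2s$ or $\max(a,b)\leq2s$.
Therefore
$$
c\leq4s.
$$

Suppose that $\kappa_N(\cC_0)$ is finite.
If $\gamma=N$, it is less than $c+2N\leq c+s$.
Otherwise $N<\gamma<qN$, so $q\geq4$.
Then $\kappa_N(\cC_0)=\kappa_N(W_c[-1-\delta])\leq c+5c/24<c+s$ by Lemma \ref{lem-crude}.
Both contradict \eqref{eq-T0}.

So $\cC_0$ has step $qN$.
Then $N=\min(\alpha,\beta)$, and \eqref{eq-T0} reads $o+\kappa_N(\cA_0\cB_0)\geq w$.
By Lemma \ref{lem-symmetry}(1), no term of $v^{-c}W_c[-1-\delta]$ cancels against $W_c[-1]$.
So Lemma \ref{lem-crude} gives
$$
o\leq c+c/18\leq c+2s/9.
$$
If $N=\alpha$, then $\kappa_N(\cA_0\cB_0)<a+2N\leq a+2b/3$.
Otherwise $N\leq\alpha/2\leq a/4$, and $\kappa_N(\cA_0\cB_0)<b+a/2$.
In both cases $o+\kappa_N(\cA_0\cB_0)<w$, a contradiction.

\subsubsection{Depth three for \texorpdfstring{$q=2$}{q=2}}

If $t-1$ has exactly $\mu$ binary digits equal to one, then $t/2^\mu\in\{1,3/2\}\cup[7/4,\infty)$.
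By Proposition \ref{prop-local}(4), it follows that
\begin{equation} \label{eq-gaps}
b/\beta,\ c/\gamma\in\{2,3\}\cup[7/2,\infty),
\quad\text{and the same holds for $a/\alpha$ if $\delta\geq3$.}
\end{equation}
Since $o$ is a multiple of $\gamma$ between $c$ and $\ang c_\gamma$, we have
$$
\ang c_\gamma-\gamma\leq o\leq\ang c_\gamma\leq3c/2.
$$
If $\delta=2$, then $v=\T^2+\T+1$.
From $W_1=(\T+x^2)u/(\T^2+\T)$, we then compute
\begin{equation} \label{eq-W1}
\td W_1=(x^2+x+1)u/v.
\end{equation}
The equality $c=2\gamma$ forces $\delta=2$ and makes $c$ a power of $2$.
In that case $\td W_c=\td W_1^c$, and so $o=c$.
Also $o=c$ if $c=3\gamma$.
We distinguish three cases.

\textit{Case 1: $N=\gamma$.}
If $a>N$, then $s>N$ and $\ang c_N<\min(o+s,w)$, contrary to \eqref{eq-T0}.
So $a=\alpha=N$ and $\delta=2$.
Then $\kappa_{2N}(\cA_1\cB_1)=2N$, and \eqref{eq-T1} forces $c=2N$.
By \eqref{eq-W1},
$$
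\td W_a\,\sigma\td W_c=\bigl((\T+x)^2(x^2+x+1)^2u^3/v^3\bigr)^N,
$$
so $\cA_1\cC_1$ has step $4N$.
Hence $[y^{2N}]\Sigma=[y^{2N}](\cC_0+\cB')$.
Since $o=2N$, this coefficient is non-zero by Lemma \ref{lem-cancel}(4).
This contradicts \eqref{eq-obstruction}.

\textit{Case 2: $N<\gamma$, $\delta=2$ and $\beta<\alpha$.}
Here $v^*=\T^{-2}v$, so $\td W_t[d]^*=\T^{dt}\td W_t[d]$ for all $t$ and $d$ by Lemma \ref{lem-symmetry}(2).
The series $\Sigma$ is the sum of the terms
$$
\cA_d\td W_b[d]\cC_d\qquad\text{and}\qquad\cA_d\td W_b[d-1]\cC_d,
$$
which $*$ multiplies by $\T^{dw-c}$ and $\T^{dw-b-c}$, respectively.
Consider $\Sigma^*-\T^{-c}\Sigma$, which also satisfies \eqref{eq-obstruction}.
For $d=0$, the first term drops out and the second is divisible by $y^{b+c}$.
Modulo $y^{b+c}$ and series of step $4N$, what remains is
$$
(\T^a-\T^{-c})\,\cA_1\cC_1\,\td W_b[0].
$$
The factor $\cA_1\cC_1$ is a unit of step $4N$.
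But $\kappa_{2N}(\td W_b[0])=\ang b_{2N}<b+4N\leq b+c$, a contradiction.

\textit{Case 3: $N<\gamma$, and $\alpha\leq\beta$ or $\delta\geq3$.}
For $\delta\geq3$, all the facts used below are symmetric in $(a,\alpha,\cA)$ and $(b,\beta,\cB)$.
So we may assume that $N=\alpha$.
As $\cC_0$ has step $2N$, \eqref{eq-T0} gives $o+\ang a_N\geq w$.
Therefore
\begin{equation} \label{eq-last}
0\leq b-2N<o-c\leq\min(c/2,\,2\gamma).
\end{equation}
In particular $o\neq c$, so $c\geq7\gamma/2\geq7N$.
Put $\kappa':=\kappa_{2N}(\cA_1\cB_1)$, so that $\kappa'<a+4N<a+c$.

Suppose that $\kappa'<b+c$, and let $\kappa:=\min(\kappa',\kappa_{2N}(\cC_0))$.
Then $\kappa<s+c$.
Since $\cC_1$ has step $4N$, we get
$$
0=[y^\kappa]\Sigma=[y^\kappa](\cA'+\cB'+\cC_0).
$$
By Lemma \ref{lem-cancel}, $\kappa$ must be an exponent of all three series.
So $\beta=N$, $\gamma=2N$ and $\kappa=\ang b_{2N}=\ang c_{2N}\geq10N$.
Then $b-2N>4N=2\gamma$, contrary to \eqref{eq-last}.

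Hence $\kappa'\geq b+c$.
This forces $\beta\geq2N$, as otherwise $\kappa'<b+4N$.
It also gives $a>b+c-4N\geq c$.
So \eqref{eq-T2} and \eqref{eq-last} yield
$$
\ang b_{2\beta}\geq c>2(b-\beta)
\qquad\text{and}\qquad
2\gamma>b-\beta.
$$
The first chain of inequalities fails if $b=2\beta$ or $b\geq6\beta$.
By \eqref{eq-gaps}, we are left with $3\beta\leq b<6\beta$.
Then $\gamma>\beta$, so $c\geq7\gamma/2\geq7\beta>6\beta=\ang b_{2\beta}$.
This last contradiction proves Proposition \ref{prop-telescope}.
\qed

\subsection{The transcendence of Thakur's values} \label{subsec-conclusion}

We can now assemble the proof of Theorem \ref{thm-main}.

\begin{proof}
(1) By Corollary \ref{cor-kernel}(1), it is enough to determine which values vanish.
Depth one is covered by the theorems of Goss and Yu.

Let $a,c$ be even.
As $\td H_a=\td W_a-\sigma\td W_a$, and likewise for $c$, the relations \eqref{eq-rel} give
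\begin{equation} \label{eq-three}
\begin{gathered}
\zeta_v(a,b)=-I(\td W_a\td H_b),\qquad
\zeta_v(b,c)=I(\td H_b\,\sigma\td W_c),\\
\zeta_v(a,b,c)=-I(\td W_a\td H_b\,\sigma\td W_c).
\end{gathered}
\end{equation}
We claim that these values are non-zero for every $b\geq1$.
For even $b$, the second is a special case of the first.
So for $\delta\geq2$, the claim follows from Proposition \ref{prop-telescope} and Corollary \ref{cor-kernel}(2).

For $\delta=1$, the claim is contained in \cite{Shen22}, and we include the short argument.
We may take $v=\T$.
For $d\geq1$, the binomial series gives
$$
\td S_d(s)=-\sum_{m\geq0,\ (q-1)\mid(m+s)}\binom{-s}{m}\T^mS_{d-1}(-m).
$$
Hence $\ord_v\td S_d(s)\geq\ord_v\td S_1(s)$.
For even $s$, sum the formula over $d$; the terms with $m=0$ cancel $\td S_0(s)=1$.
So $\ord_v\td W_s(d)\geq\ord_v\td W_s(1)>0$ for $d\geq1$.
Both $\td S_1(s)$ and $\td W_s(1)$ are non-zero, as they have a pole at $\T=1$.
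Thus, in each of the sums on the right of \eqref{eq-three}, the first non-zero term has smaller valuation than all later terms.
The claim follows.

Corollary \ref{cor-kernel}(3) now handles every other index.
An index of depth two not covered by \eqref{eq-three} splits into two odd entries.
An index of depth three not covered by \eqref{eq-three} has an odd entry at one end, so it splits into that entry and an index of depth two.
An index of depth at least four splits into two indices of depth at least two, and we conclude by induction.

(2) Ordering the summation variables writes a product of iterated sums as a sum of iterated sums of the same total weight.
The reduction in the proof of Corollary \ref{cor-kernel} is defined over $k$.
So $\mathcal Z_w$ lies in the $k$-span of the $I(\bP)$, where $\bP$ has weight $w$ and letters in $V$.
Now apply Proposition \ref{prop-independent}.

(3) For odd $s$, we have $\zeta_v(s)\neq0$, so $\td H_s\notin(1-\sigma)\cJ$.
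These elements have distinct weights, so $V$ may be chosen to contain all of them.
Proposition \ref{prop-independent} then gives the assertion.
\end{proof}

\end{document}
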